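\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,fullpage}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Ad}{\mathbb{A}}
\newcommand{\Af}{\mathbb{A}^{\infty}}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
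\newcommand{\sP}{\mathscr{P}}
\newcommand{\sX}{\mathscr{X}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\f}{\mathbf{f}}
\newcommand{\vp}{\varphi}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Ch}{\operatorname{Ch}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dens}{\operatorname{dens}}

\begin{document}

\title{Non-vanishing of anticyclotomic twists of Hilbert modular forms, uniformly in the weight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi$ be a Hilbert newform of weight $(k_i)$ and let $\chi$ be an anticyclotomic Hecke character of a CM extension $E$, whose infinity type $(j_i)$ satisfies $|j_i|<k_i/2$. Suppose that $\pi$ does not have CM by $E$ and that the root number is $+1$. We prove that the central value $L(\frac12,\pi,\chi)$ is non-zero for almost all such $\chi$ of bounded conductor, for each individual $\pi$ of bounded level and large weight. This holds already in runs of twists whose length does not depend on the weight. The proof interpolates the toric periods of eigenforms of all weights and all slopes by a single $p$-adic difference equation.
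\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Fix a totally real field $F$ of degree $g$ and a totally imaginary quadratic extension $E/F$. Let $\pi$ be a Hilbert newform over $F$ of weight $(k_1,\dots,k_g)$ and trivial central character, and let $\chi$ be an anticyclotomic Hecke character of $E$ of infinity type $(j_1,\dots,j_g)$. We call the pair $(\pi,\chi)$ \emph{balanced} if $|j_i|<k_i/2$ for every $i$. One expects that for almost all pairs, the Rankin--Selberg $L$-function $L(s,\pi,\chi)$ vanishes at its centre to the least order that its root number allows. Our goal is to prove this for balanced pairs of root number $+1$, as the weight grows and with no averaging over $\pi$ (Theorem~\ref{thm_main} below).

Our starting point is the work of B\"uy\"ukboduk and Lei \cite{BL}. When $F=\QQ$ and the Heegner hypothesis holds, balanced pairs have root number $-1$, and they carry the generalized Heegner cycles of \cite{BDP}, which are interpolated in \cite{BL} in both $k$ and $j$. These cycles are controlled by the $p$-adic $L$-function of \cite{BDP}. That function is a bounded measure whatever the slope of $\pi$, so Weierstrass preparation limits its zeros. This tool is missing when the root number is $+1$. The balanced central values are interpolated by a measure if $\pi$ is ordinary \cite{CH}, but in positive slope one only obtains unbounded distributions, and the slopes are not bounded as the weight grows.

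We replace the measure by a recurrence in the infinity type. The argument has three steps.
\begin{itemize}
\item In Section~\ref{sec_family} we choose a prime $p$ which splits in $F$ into primes inert in $E$. We place the quaternionic eigenforms of all weights in one Noetherian family, whose special fibre is a mod $p$ representation of $\PGL_2(\Qp)$ of finite length. The facts we need on such representations are proved in Appendix~\ref{app}, by means of $(\vp,\Gamma)$-modules.
\item In Section~\ref{sec_rec} we deduce that the toric periods satisfy a linear difference equation in $j_1$, with coefficients in a Noetherian ring that does not depend on $\pi$. Consequently, if a positive proportion of the periods vanish, then for some forms of arbitrarily large weight they vanish along a complete arithmetic progression of a fixed modulus.
\item In Section~\ref{sec_prog} we change to a second prime, adapted to that modulus. There the vanishing produces a large $\PGL_2(\Zp)$-stable space of mod $p$ forms that is killed by a fixed sum of CM points. We rule this out by Frobenius descent together with the equidistribution theorem of Cornut and Vatsal.
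\end{itemize}

We first introduce the notation needed to state the results.

\subsection{Set up}
Write $\Ad$ and $\Af$ for the ad\`eles and the finite ad\`eles of $F$, write $\eta$ for the quadratic character attached to $E/F$, and write $c$ for the conjugation of $E/F$. Extend the real embeddings $\sigma_1,\dots,\sigma_g$ of $F$ to embeddings $E\hookrightarrow\CC$. Let $T$ be the $F$-torus $E^\times/F^\times$ and put $\alpha_i(z)=\sigma_i(z/z^c)$.

For a finite place $v$, let $A_v$ be the maximal compact subgroup of $T(F_v)$. It equals $T(F_v)$ unless $v$ splits in $E$. Put $A=\prod_vA_v$. Then $T(\Af)/A$ is torsion-free, and both $T(F)\cap A$ and $T(F)\backslash T(\Af)/A$ are finite.

\subsubsection{Characters}
An \emph{anticyclotomic character} is a continuous character $\chi$ of $T(F)\backslash T(\Ad)$. It has \emph{type} $j=(j_i)\in\ZZ^g$ if its archimedean component is $\prod_i\alpha_i^{j_i}$. We fix an open subgroup $A'\subset A$, that is, a bound for the conductor, and we let $\sX$ be the group of anticyclotomic characters that are trivial on $A'$.

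We also fix an anticyclotomic character $\xi$ that is trivial on $A$ and has type $(w,0,\dots,0)$ with $w\ge1$. Such a character exists whenever $w$ is a multiple of the order of $T(F)\cap A$.

\subsubsection{Forms}
Fix a non-zero ideal $\fn\subset\cO_F$. Let $\sP$ be the set of cuspidal automorphic representations $\pi$ of $\PGL_2(\Ad)$ of conductor dividing $\fn$ which are discrete series of some even weight $k_i\ge2$ at each $\sigma_i$, and which satisfy
\begin{itemize}
\item[{\bf (nCM)}] $\pi\not\cong\pi\otimes\eta$.
\end{itemize}
We write $L(s,\pi,\chi)$ for the $L$-function of $\pi_E\otimes\chi$, normalized to have centre $\frac12$, and $\epsilon(\pi,\chi)\in\{\pm1\}$ for its root number. If $(\pi,\chi)$ and $(\pi,\chi\xi^m)$ are both balanced, they have the same root number; see \S\ref{subsec_signs}.

\subsection{Results}
Our main result is the following.

\begin{theorem}\label{thm_main}
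For every $\delta>0$ there is a constant $H_0=H_0(E/F,\fn,A',\xi,\delta)$ with the following property. Let $\pi\in\sP$, $\chi\in\sX$ and $H\ge H_0$. Suppose that $(\pi,\chi\xi^m)$ is balanced for $0\le m<H$ and that $\epsilon(\pi,\chi)=+1$. Then
\[
\#\left\{0\le m<H:\ L(\tfrac12,\pi,\chi\xi^m)=0\right\}\le\delta H .
\]
\end{theorem}

The constant $H_0$ depends neither on $\pi$ nor on any of the $k_i$ or $j_i$. The families in the theorem can therefore have bounded size while their analytic conductors tend to infinity. We assume nothing about ramification, slopes or residual representations. The proof is completed in \S\ref{subsec_end}.

\begin{corollary}\label{cor_main}\leavevmode
\begin{itemize}
\item[i)] For $\pi\in\sP$, let $\sX^+(\pi)$ be the finite set of $\chi\in\sX$ for which $(\pi,\chi)$ is balanced and has root number $+1$. Then
\[
\#\left\{\chi\in\sX^+(\pi):L(\tfrac12,\pi,\chi)=0\right\}=o\left(\#\sX^+(\pi)\right)\qquad\text{as }\max_ik_i\to\infty,
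\]
uniformly for $\pi\in\sP$.
\item[ii)] For every $n\ge1$ there is an integer $H$ with the following property. If $\pi_1,\dots,\pi_n\in\sP$ and $\chi\xi^m\in\bigcap_l\sX^+(\pi_l)$ for $0\le m<H$, then $\prod_lL(\frac12,\pi_l,\chi\xi^m)\ne0$ for one of these $m$.
\end{itemize}
\end{corollary}

\begin{proof}
For (i), renumber the embeddings so that $k_1$ is the largest weight, and choose $\xi$ accordingly. Then $\sX^+(\pi)$ is a disjoint union of runs $\{\chi\xi^m\}_{0\le m<H}$ with $H\ge\lfloor(k_1-1)/w\rfloor$, and we apply the theorem to each run. For (ii), take $\delta<1/n$.
\end{proof}

\begin{remark}\leavevmode
\begin{itemize}
\item[i)] If {\bf (nCM)} fails, then $L(s,\pi,\chi)$ is a product of two self-dual Hecke $L$-functions, and both factors can have root number $-1$. Forms with CM by a field other than $E$ are allowed.
\item[ii)] The proof does not give a value for $H_0$, nor a lower bound for the non-zero central values. It says nothing about one prescribed character $\chi$, and we make no claim about root number $-1$.
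\end{itemize}
\end{remark}

\subsection{Related prior work}
For a fixed form and characters of growing conductor, non-vanishing is due to Vatsal \cite{Va} and Cornut--Vatsal \cite{CV07}. It was refined by Chida--Hsieh \cite{CH} and Hung \cite{Hung}. The infinity type is fixed in these works, and the size required of the conductor depends on the form. For Hecke $L$-functions of growing infinity type, see Greenberg \cite{Gr}. For the range $|j_i|\ge k_i/2$, where bounded $p$-adic $L$-functions exist, see \cite{BDP} and Hsieh \cite{Hs}.

In the weight aspect, the method of moments averages over the form. Balkanova and Frolenkov \cite{BF} obtain the proportion $1/5$ for the standard $L$-functions of level one, and Hamieh and Tanabe \cite{HT} treat Rankin--Selberg convolutions of two Hilbert forms of growing weight. Using modular forms modulo $2$, Xue \cite{Xue} improved the first of these results, and Jin \cite{Jin} proved that $L(f,k/2)\ne0$ for every eigenform $f$ of level one and weight divisible by $4$. We know of no earlier result in the literature that gives even a positive proportion in Corollary~\ref{cor_main}(i).

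Several ideas in the proof come from elsewhere. The use of Ratner's theorem to separate CM points is due to Vatsal and Cornut. B\'ezivin \cite{Be} showed that the zeros of suitable holonomic sequences form arithmetic progressions up to a set of density zero, and the Noetherian induction in \S\ref{subsec_density} is modelled on that of Bell--Ghioca--Tucker \cite{BGT}. Microlocalization of Iwasawa modules was developed by Ardakov--Wadsley \cite{AW}, and Fu \cite{Fu} applied it to automorphic forms of large weight. Frobenius descent by means of derivations appears in \cite{AWZ}. Results close to Proposition~\ref{prop_Ch} can be found in \cite{Mo,BHHMS}. The deep local inputs are the theorems of Colmez \cite{Col} and of Pa\v{s}k\=unas \cite{Pa}; we quote the latter in the form given in \cite{PT}.

\section{Toric periods and a formula of Waldspurger}\label{sec_periods}

\subsection{Local signs and test vectors}\label{subsec_signs}
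Let $\Sigma(\pi,\chi)$ be the set of places $v$ with $\Hom_{T(F_v)}(\pi_v\otimes\chi_v,\CC)=0$. We recall the theorem of Tunnell and Saito \cite{Tu,Sa}; see also \cite[Chapter~1]{YZZ}. If $v\in\Sigma(\pi,\chi)$, then $v$ does not split in $E$, the representation $\pi_v$ is a discrete series, and its Jacquet--Langlands transfer to the division algebra contains the character $\chi_v^{-1}$ of $T(F_v)$. Moreover $\epsilon(\pi,\chi)=(-1)^{\#\Sigma(\pi,\chi)}$.

For a balanced pair, $\Sigma(\pi,\chi)$ contains all archimedean places. Its finite places divide $\fn$ and depend only on $\pi$ and $\chi|_A$. If the root number is $+1$, then $\Sigma(\pi,\chi)$ is thus the ramification set of a totally definite quaternion algebra $B\supset E$. There are finitely many possibilities for $B$ and for $\chi_0=\chi|_A$. It suffices to prove Theorem~\ref{thm_main} for each of them, so \emph{we fix $B$ and $\chi_0$ from now on}.

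Let $G\supset T$ be the $F$-group $B^\times/F^\times$. Let $\eta_B:G(\Af)\to\{\pm1\}$ be the composite of the reduced norm with $\eta$. It is trivial on $G(F)$ and on $T(\Af)$. We write $\pi^B$ for the finite part of the Jacquet--Langlands transfer of $\pi$ to $G$.

\begin{lemma}\label{lem_test}
There is a compact open subgroup $U=\prod_vU_v\subset\ker\eta_B$, normalized by $A$, with the following property. Whenever $\pi\in\sP$, $\chi|_A=\chi_0$ and $\Sigma(\pi,\chi)$ is the ramification set of $B$, the representation $\pi^B$ has a non-zero $U$-fixed vector on which $A$ acts by $\chi_0^{-1}$.
\end{lemma}

\begin{proof}
Outside a finite set of places that does not depend on $\pi$, we take for $U_v$ a hyperspecial subgroup containing $A_v$, and we use the spherical vector. Let $v$ be one of the remaining places.

Only finitely many discrete series of $\PGL_2(F_v)$ have conductor dividing $\fn$. Each of those that occur provides a $\chi_0^{-1}$-eigenvector for $A_v$, by Tunnell--Saito if $v$ is non-split and by the Kirillov model if $v$ is split. A small enough $U_v$ fixes all these vectors.

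Otherwise $B_v$ is split and $\pi_v$ is an irreducible principal series. Choose a Borel subgroup $Q$ with $Q\cap T(F_v)=1$, and realize $\pi_v$ on the functions with $\phi(qx)=\mu(q)\phi(x)$ for $q\in Q$. The conductor of $\mu$ is bounded. So there is a compact open subgroup $U'$, normalized by $A_v$ and independent of $\pi$, such that $\mu$ is trivial on $Q\cap U'$ and $\chi_0$ is trivial on $A_v\cap U'$. By compactness, there is an open subgroup $U_v\subset U'$, normalized by $A_v$, with $Q\cap A_vU_v\subset U'$. The function $qau\mapsto\mu(q)\chi_0(a)^{-1}$ on $QA_vU_v$, extended by zero, is then well defined, and it is the vector we need.
\end{proof}

\subsection{Periods of quaternionic eigenforms}
Let $(\rho_i,V_i)$ be the irreducible algebraic representation of $G\otimes_{F,\sigma_i}\CC$ of dimension $k_i-1$, and let $(\rho,V)$ be the tensor product of the $V_i$. For $|n|<k_i/2$, choose a non-zero linear form $\lambda_{i,n}$ on $V_i$ such that $\lambda_{i,n}\circ\rho_i(z)=\alpha_i(z)^n\lambda_{i,n}$ for $z\in T$. We abbreviate $\lambda_{1,n}$ to $\lambda_n$.

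Let $S_k$ be the space of smooth functions $f:G(\Af)\to V$ with $f(\gamma x)=\rho(\gamma)f(x)$ for $\gamma\in G(F)$. It is a multiplicity-free sum of irreducible representations of $G(\Af)$, and its infinite-dimensional summands are the $\pi^B$ with $\pi$ of weight $k$.

\begin{defn}\label{def_period}\leavevmode
\begin{itemize}
\item[i)] An \emph{eigenform} is a non-zero $f\in S_k^U$, for some $k$, which lies in some $\pi^B$ with $\pi\not\cong\pi\otimes\eta$, and which satisfies $f(xa)=\chi_0(a)^{-1}f(x)$ for $a\in A$.
\item[ii)] We let $\Omega$ be the set of balanced pairs $(f,\chi)$, where $f$ is an eigenform and $\chi$ is an anticyclotomic character with $\chi|_A=\chi_0$.
\item[iii)] Fix a set $\mathrm{Cl}\ni1$ of representatives for $T(F)\backslash T(\Af)/A$. For $(f,\chi)\in\Omega$ we put
\[
P(f,\chi)=\sum_{a\in\mathrm{Cl}}\chi(a)\,(\lambda_{1,j_1}\otimes\dots\otimes\lambda_{g,j_g})(f(a)).
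\]
\end{itemize}
\end{defn}

The sum $P(f,\chi)$ is a non-zero multiple of the integral over $T(F)\backslash T(\Ad)$ of $\chi$ against the automorphic form $x\mapsto(\otimes_i\lambda_{i,j_i})(\rho(x_\infty)^{-1}f(x^\infty))$. By Waldspurger's formula \cite{Wa}, \cite[Theorem~1.4]{YZZ}, all such integrals vanish when the central value does:
\begin{equation}\label{eq_wald}
L(\tfrac12,\pi,\chi)=0\ \Longrightarrow\ P(f,\chi)=0\quad\text{for every eigenform } f\in\pi^B .
\end{equation}

\section{Eigenforms of all weights in one $p$-adic family}\label{sec_family}

\subsection{$p$-adic avatars}\label{subsec_avatars}
We call a prime $p\ge5$ \emph{good} if it splits completely in $F$ and if, for every $\p\mid p$, the prime $\p$ is inert in $E$, the algebra $B_\p$ is split, and $U_\p$ is hyperspecial and contains $T(F_\p)$. Given the splitting conditions, the last two requirements exclude only finitely many primes.

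Fix a good prime $p$ and an isomorphism $\CC\cong\overline{\QQ}_p$. Let $\p_i$ be the prime of $F$ determined by $\sigma_i$. Put
\[
G_i=G(F_{\p_i})\cong\PGL_2(\Qp),\qquad K_i=U_{\p_i}\cong\PGL_2(\Zp),\qquad T_i=T(F_{\p_i})\subset K_i,
\]
and let $K_i^1\subset K_i$ be the first congruence subgroup. The character $\alpha_i$ identifies $T_i$ with the group of elements of norm one in the unramified quadratic extension $\QQ_{p^2}$. We write $\p=\p_1$, $K=K_1$, $K^1=K^1_1$ and $A^\p=\prod_{v\ne\p}A_v$.

Consider the profinite set
\[
\cY=G(F)\backslash G(\Af)/U^p .
\]
It is a finite union of orbits of $\prod_iK_i$. The groups $\prod_iG_i$ and $A$ act by right translation on functions on $\cY$.

\begin{defn}
For $(f,\chi)\in\Omega$ we define the continuous functions
\[
\widetilde f:\cY\to V,\quad\widetilde f(x)=\rho(x_p)^{-1}f(x),\qquad\qquad
\f_\chi=(\mathrm{id}\otimes\lambda_{2,j_2}\otimes\dots\otimes\lambda_{g,j_g})\circ\widetilde f:\cY\to V_1,
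\]
and the continuous character $\widehat\chi(a)=\chi(a)\prod_i\alpha_i(a_{\p_i})^{j_i}$ of $T(F)\backslash T(\Af)$. The character $\widehat\xi$ is defined by the same formula.
\end{defn}

Each of these objects is defined over a finite extension of $\Qp$. The function $\f_\chi$ is unchanged when $\chi$ is multiplied by a power of $\xi$. The definitions give
\begin{equation}\label{eq_equiv}
\f_\chi(y\kappa)=\rho_1(\kappa)^{-1}\f_\chi(y)\quad(\kappa\in K),\qquad\f_\chi(ya)=\widehat\chi(a)^{-1}\f_\chi(y)\quad(a\in A^\p),
\end{equation}
\begin{equation}\label{eq_period}
P(f,\chi)=\sum_{a\in\mathrm{Cl}}\widehat\chi(a)\,\lambda_{j_1}(\f_\chi(a)).
\end{equation}

\subsection{Finiteness}
Let $L/\Qp$ be a finite extension with ring of integers $\cO$, uniformizer $\varpi$ and residue field $\FF$. Let $\cM$ be the module of $\cO$-valued measures on $\cY$. It is the Pontryagin dual of the space $C(\cY,L/\cO)$ of continuous functions, and we give it the contragredient action of $\prod_iG_i$. An endomorphism of $C(\cY,L/\cO)$ induces one of $C(\cY,\cO)$ and, by transposition, one of $\cM$. Integration extends $\f_\chi$ to a continuous $K$-equivariant map $\cM\to V_1$.

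We use the following theorem. The category of locally finite smooth $\cO$-torsion representations of $\PGL_2(\Qp)$ is a product of blocks. Each block $\mathfrak B$ is anti-equivalent to the category of pseudo-compact modules over a ring $E_{\mathfrak B}$, whose centre $Z_{\mathfrak B}$ acts functorially on the objects of $\mathfrak B$.

\begin{theorem}[Pa\v{s}k\=unas; see {\cite[Theorem~1.1 and Corollary~1.5]{PT}}]\label{thm_PT}
After a finite extension of $L$, any given block splits into finitely many blocks $\mathfrak B$ for which $Z_{\mathfrak B}$ is a complete local Noetherian $\cO$-algebra with residue field $\FF$ and $E_{\mathfrak B}$ is a finitely generated $Z_{\mathfrak B}$-module.
\end{theorem}

Let $\Pi$ be an admissible representation in such a block. Its socle has finite length, so the associated module is finitely generated over $E_{\mathfrak B}$, and hence over $Z_{\mathfrak B}$. It follows that the subrepresentation of $\Pi$ killed by the maximal ideal of $Z_{\mathfrak B}$ has finite length.

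\begin{proposition}\label{prop_family}
If $L$ is large enough, there are commuting, locally nilpotent $G_1$-endomorphisms $z_1,\dots,z_s$ of $C(\cY,L/\cO)$ with the following properties.
\begin{itemize}
\item[i)] For every $n\ge1$, the common kernel of $z_1^n,\dots,z_s^n$ on $C(\cY,\FF)$ is an admissible representation of $G_1$ of finite length.
\item[ii)] For every $(f,\chi)\in\Omega$, each $z_l$ acts on $\f_\chi$ by a scalar $z_l(\f_\chi)$ with $|z_l(\f_\chi)|\le|\varpi|$.
\end{itemize}
\end{proposition}

\begin{proof}
As a representation of $G_i$, the space $C(\cY,L/\cO)$ is a union of admissible subrepresentations. It is therefore locally finite \cite[Theorem~2.3.8]{Em}. Its block decomposition is stable under $\prod_lG_l$, and each non-zero summand meets the finite group $C(\cY,\FF)^{\prod_lK^1_l}$ non-trivially. So only finitely many blocks occur, and we may enlarge $L$ so that Theorem~\ref{thm_PT} applies to all of them.

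Let $\fr_i$ be the Jacobson radical of the product of the centres of these blocks. Its elements act locally nilpotently. They commute with $G_i$ and with every $G_i$-endomorphism, in particular with the other $G_l$ and $\fr_l$ and with the Hecke algebra of $U^p$. Let $\gamma_i$ be a topological generator of $T_i\cap K_i^1\cong\Zp$. As our endomorphisms we take finite sets of generators of $\fr_1,\dots,\fr_g$, together with $\gamma_2-1,\dots,\gamma_g-1$.

i) Let $\Pi_i\subset C(\cY,\FF)$ be the common kernel of $\fr_l$ and $\gamma_l-1$ for all $l>i$. We show by descending induction that $\Pi_i$ is an admissible representation of $G_1\times\dots\times G_i$. This is clear for $i=g$. Assume it for some $i\ge2$, and let $K'$ be a compact open subgroup of $G_1\times\dots\times G_{i-1}$. Then $\Pi_i^{K'}$ is admissible for $G_i$, so $\Pi_i^{K'}[\fr_i]$ has finite length. Its space of $\gamma_i$-invariants is $\Pi_{i-1}^{K'}$, and this is finite by Corollary~\ref{cor_torus}. The induction is complete, and it shows that $\Pi_1[\fr_1]$ is admissible of finite length. This is the case $n=1$. The general case follows by d\'evissage.

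ii) The operator $\gamma_i-1$ acts on $\f_\chi$ by $\alpha_i(\gamma_i)^{-j_i}-1$, which is divisible by $p$. Now let $z\in\fr_i$. The map $f\mapsto\widetilde f$ identifies $S_k^U$ with $(C(\cY,\cO)\otimes_\cO V)^{\prod_lK_l}$. Thus $z$ acts on $S_k^U$, commuting with the Hecke algebra of $U^p$. By strong multiplicity one, $(\pi^B)^U$ is an irreducible Hecke module that occurs once in $S_k^U$. Hence $z$ acts by a scalar on $\widetilde f$, and by the same scalar on $\f_\chi$.

To bound this scalar, we replace $z$ by a power that kills $C(\cY,\FF)^{\prod_lK_l^1}$; this does not affect (i). Then $z\cM\subset\mathfrak m\cM$, where $\mathfrak m$ is the maximal ideal of $\cO[[\prod_lK_l^1]]$. Give $V$ the norm attached to its standard lattice, on which $\prod_lK^1_l$ acts trivially modulo $p$. We obtain $\|z\widetilde f\|\le|\varpi|\,\|\widetilde f\|$ for the supremum norm, as required.
\end{proof}

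\section{Interpolation of toric periods}\label{sec_rec}
In this section we fix any good prime $p$. Good primes exist by the Chebotarev density theorem: any large prime whose Frobenius in the Galois closure of $E$ is complex conjugation will do.

\subsection{A difference equation}
The next theorem is our substitute for a bounded $p$-adic $L$-function.

\begin{theorem}\label{thm_rec}
There exist a graded Noetherian ring $\sA$, two graded endomorphisms $\tau_+$ and $\tau_-$ of $\sA$, and for each $(f,\chi)\in\Omega$ a ring homomorphism $\sA\to\CC_p$, written $\Phi\mapsto\Phi(f,\chi)$, with the following properties.
\begin{itemize}
\item[i)] There is a homogeneous $\mathbf P\in\sA$ such that $\mathbf P(f,\chi)=P(f,\chi)$ for all $(f,\chi)\in\Omega$.
\item[ii)] If $(f,\chi)$ and $(f,\chi\xi^{\pm1})$ both belong to $\Omega$, there is a constant $c\ne0$ such that
\[
(\tau_\pm\Phi)(f,\chi)=c^{\deg\Phi}\,\Phi(f,\chi\xi^{\pm1})\qquad\text{for all homogeneous }\Phi\in\sA.
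\]
\end{itemize}
\end{theorem}

We prepare the proof with a finiteness lemma. Choose an ordered basis $h_1,h_2,h_3$ of the uniform group $K^1$ such that $h_1$ generates $T_1\cap K^1$, and put $b_i=h_i-1$. Then $\operatorname{gr}\FF[[K^1]]=\FF[x_1,x_2,x_3]$, where $x_i$ is the symbol of $b_i$.

By Proposition~\ref{prop_family}(i), the module $\overline\cM=\cM/(\varpi,z_1,\dots,z_s)\cM$ is dual to an admissible representation of $G_1$ of finite length. Choose finitely many $m_i\in\cM$ whose images generate $\overline\cM$ over $\FF[[K^1]]$. By the topological Nakayama lemma, they generate $\cM$ over $\Lambda=\cO[[z_1,\dots,z_s]][[K^1]]$.

By Proposition~\ref{prop_Ch}, the characteristic variety of $\overline\cM$ lies in a union $\mathcal N$ of $p+1$ lines, and $x_1$ vanishes identically on none of them. So for each $i$ there are finitely many elements of $\FF[[K^1]]$ which kill the image of $m_i$, and whose symbols $Q_{i\nu}$ have all their common zeros in $\mathcal N$. We expand these elements in the monomials $b^\beta=b_1^{\beta_1}b_2^{\beta_2}b_3^{\beta_3}$ and lift their non-zero coefficients to $\cO$. This gives $\mu_{i\nu}\in\cO[[K^1]]$, with no monomials of degree less than $\deg Q_{i\nu}$, such that
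\begin{equation}\label{eq_rel}
\mu_{i\nu}m_i\in(\varpi,z_1,\dots,z_s)\cM .
\end{equation}

Choose $r\in p^\QQ$ with $1/p<r<1$ and $r^{\deg Q_{i\nu}}>|\varpi|$ for all $i$ and $\nu$. Let $L'/L$ be a finite extension which contains $\QQ_{p^2}$, the numbers $\widehat\xi(a)$ for $a\in\mathrm{Cl}$, and an element $\varrho$ with $|\varrho|=r$. We write $\cO'$, $\varpi'$ and $\FF'$ for the objects attached to $L'$. Put
\[
\cR=\Big\{\sum_{\beta,\beta'}c_{\beta\beta'}\,(b/\varrho)^\beta(z/\varpi)^{\beta'}:\ c_{\beta\beta'}\in\cO',\ c_{\beta\beta'}\to0\Big\}.
\]
This is the unit ball of the Tate algebra, in the central variables $z_l/\varpi$, over the distribution algebra $D_r(K^1,L')$. It contains $\Lambda$. Because $r>1/p$, it follows from \cite[Theorem~4.5]{ST} that $\cR/\varpi'\cR$ is the commutative polynomial ring $\FF'[x_1,x_2,x_3,\bar z_1,\dots,\bar z_s]$, where $x_i$ and $\bar z_l$ are now the classes of $b_i/\varrho$ and $z_l/\varpi$. Consider the commutative subring
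\[
\cS=\cO'\langle b_1/\varrho,\ z_1/\varpi,\dots,z_s/\varpi\rangle\subset\cR .
\]

Let $\mathcal V=\prod_\f V_1\otimes\CC_p$, where $\f$ runs over all the functions $\f_\chi$ with $(f,\chi)\in\Omega$, and $V_1$ is the target of $\f$. On the factor indexed by $\f$ we let $K^1$ act through $\rho_1$ and $z_l$ through $z_l(\f)$. For the standard norm on $V_1$ we have $\|b_i\|\le1/p<r$, and we also have $|z_l(\f)|\le|\varpi|$. So $\cR$ acts on each factor by operators of norm at most one. The map $\cM\to\mathcal V$ given by $m\mapsto(\f(m))_\f$ is $\Lambda$-linear. Let $N\subset\mathcal V$ be the $\cR$-module generated by its image.

\begin{lemma}\label{lem_fg}
The module $N$ is finitely generated over $\cS$.
\end{lemma}

\begin{proof}
The images of the $m_i$ generate $N$ over $\cR$. The element $\varrho^{-\deg Q_{i\nu}}\mu_{i\nu}$ belongs to $\cR$ and reduces to $Q_{i\nu}$ modulo $\varpi'$. By \eqref{eq_rel}, it sends the image of $m_i$ into $\varrho^{-\deg Q_{i\nu}}\varpi N\subset\varpi'N$. Hence $N/\varpi'N$ is a finitely generated module over $\cR/\varpi'\cR$ whose support lies in the product of $\mathcal N$ with affine $s$-space.

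That product is finite over $\operatorname{Spec}\FF'[x_1,\bar z_1,\dots,\bar z_s]$. So there are $v_1,\dots,v_q\in N$ with $N=\sum_i\cS v_i+\varpi'N$. The ring $\cS$ is $\varpi'$-adically complete, and $N$ has bounded image in each factor of $\mathcal V$. Successive approximation therefore gives $N=\sum_i\cS v_i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_rec}]
The Lie algebra of $K$ is spanned by the $\log h_i$, and the series $\log(1+b_i)$ converge in $\cR[1/p]$. Thus $\operatorname{Lie}(K)\otimes L'$ acts on $N[1/p]$, and on each factor of $\mathcal V$ it acts by the derivative of $\rho_1$. It contains the two root vectors of $T_1$. We label them $\partial_\pm$ so that $\lambda_n\circ\partial_\pm$ is a non-zero multiple of $\lambda_{n\pm1}$ whenever $|n|$ and $|n\pm1|$ are both less than $k_1/2$.

Let $v_1,\dots,v_q$ be generators of $N$ over $\cS$. There are matrices $M^\pm$ over $\cS[1/p]$ such that
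\[
\partial_\pm^{\,w}v_i=\sum_{i'}M^\pm_{ii'}v_{i'} .
\]
For $a\in\mathrm{Cl}$, write the image in $N$ of the Dirac measure at $a$ as $\sum_is_{ai}v_i$ with $s_{ai}\in\cS$.

Let $\cS'=L'\langle J,z_1/\varpi,\dots,z_s/\varpi\rangle$, where $J$ is a new variable. As $\alpha_1(h_1)\equiv1\bmod p$, the substitution $b_1\mapsto\exp(J\log\alpha_1(h_1))-1$ defines a homomorphism $\cS[1/p]\to\cS'$. For $u\in\cS[1/p]$, for $v$ in the factor of $\mathcal V$ indexed by $\f$, and for $|n|<k_1/2$, we have
\begin{equation}\label{eq_diag}
\lambda_n(uv)=u|_{J=n,\,z=z(\f)}\cdot\lambda_n(v).
\end{equation}

We now define $\sA=\cS'[C_a:a\in\mathrm{Cl}][W_1,\dots,W_q]$, graded by the degree in the variables $W_i$. The homomorphism attached to $(f,\chi)$ is given by
\[
J\mapsto j_1,\qquad z_l\mapsto z_l(\f_\chi),\qquad C_a\mapsto\widehat\chi(a),\qquad W_i\mapsto\lambda_{j_1}(v_{i,\f_\chi}),
\]
where $v_{i,\f}$ denotes the component of $v_i$ at $\f$. By \eqref{eq_period} and \eqref{eq_diag}, the element $\mathbf P=\sum_{a,i}C_as_{ai}W_i$ satisfies (i).

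Let $\tau_\pm$ fix $L'$ and the $z_l$, and let it act on the other variables by
\[
J\mapsto J\pm w,\qquad C_a\mapsto\widehat\xi(a)^{\pm1}C_a,\qquad W_i\mapsto\sum_{i'}M^\pm_{ii'}W_{i'} .
\]
In the situation of (ii) we have $\lambda_{j_1}\circ\partial_\pm^{\,w}=c\,\lambda_{j_1\pm w}$ with $c\ne0$, and $\f_{\chi\xi^{\pm1}}=\f_\chi$. So \eqref{eq_diag} gives $(\tau_\pm W_i)(f,\chi)=c\,W_i(f,\chi\xi^{\pm1})$. The corresponding identity in degree zero is clear, and (ii) follows.
\end{proof}

\subsection{From positive density to arithmetic progressions}\label{subsec_density}

\begin{defn}
Let $d\ge1$. A pair $(f,\chi)\in\Omega$ is \emph{$d$-degenerate} if $P(f,\chi\xi^{dm})=0$ for every $m\in\ZZ$ such that $(f,\chi\xi^{dm})$ is balanced.
\end{defn}

\begin{proposition}\label{prop_AP}
Let $\delta>0$. Suppose we are given $(f_n,\chi_n)\in\Omega$ and integers $H_n\to\infty$ such that $(f_n,\chi_n\xi^m)\in\Omega$ for $0\le m<H_n$, and such that $P(f_n,\chi_n\xi^m)=0$ for at least $\delta H_n$ of these $m$. Then there is a $d\ge1$ for which $d$-degenerate pairs exist with $k_1$ arbitrarily large.
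\end{proposition}

\begin{proof}
Call a subset of $\Omega$ \emph{closed} if it is the set of common zeros of some homogeneous elements of $\sA$. Since $\sA$ is Noetherian, closed sets satisfy the descending chain condition. For $\cZ\subset\Omega$, put
\[
\dens(\cZ)=\limsup_{n\to\infty}\frac1{H_n}\,\#\{0\le m<H_n:(f_n,\chi_n\xi^m)\in\cZ\}.
\]
The zero set of $\mathbf P$ is closed and has positive density. Choose a closed subset $\cZ$ of it that is minimal subject to $\delta':=\dens(\cZ)>0$, and let $I$ be a set of homogeneous equations for $\cZ$.

For infinitely many $n$, the pair $(f_n,\chi_n\xi^m)$ lies in $\cZ$ for at least $\delta'H_n/2$ values of $m$ in $[0,H_n)$. At most $\delta'H_n/4$ of the gaps between consecutive such values exceed $4/\delta'$. Hence there is a positive integer $d\le4/\delta'$ for which both of the sets
\[
\cZ_\pm=\{(f,\chi)\in\cZ:(f,\chi\xi^{\pm d})\in\cZ\}
\]
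have positive density.

If $(f,\chi)$ and $(f,\chi\xi^{\pm d})$ are balanced, so are the pairs between them. In that case Theorem~\ref{thm_rec}(ii) shows that $(f,\chi\xi^{\pm d})\in\cZ$ if and only if $\tau_\pm^dI$ vanishes at $(f,\chi)$. Thus $\cZ_\pm$ is contained in the closed subset of $\cZ$ cut out by $\tau^d_\pm I$. By minimality, $\tau_+^dI$ and $\tau_-^dI$ vanish on all of $\cZ$.

So $\cZ$ is stable under multiplication by $\xi^{\pm d}$, as long as one remains in the balanced range. Every pair in $\cZ$ is therefore $d$-degenerate. Finally, $\cZ$ contains a pair with first entry $f_n$ for infinitely many $n$, and the weight $k_1$ of $f_n$ exceeds $H_n$.
\end{proof}

\section{Non-vanishing along arithmetic progressions}\label{sec_prog}
The aim of this section is to prove the following statement.

\begin{theorem}\label{thm_prog}
For each $d\ge1$, the weight $k_1$ is bounded on the set of $d$-degenerate pairs.
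\end{theorem}

After replacing $\xi$ by $\xi^d$ and $w$ by $dw$, we may assume that $d=1$. Being degenerate is a property of complex numbers, so we are free to choose a new prime.

\subsection{The second prime}
The numbers $\xi(a)$ with $a\in\mathrm{Cl}$ are algebraic, because a power of $a$ lies in $T(F)A$. They have absolute value one. Consider a Galois number field in $\CC$ that contains the fields $\sigma_i(E)$ and all $w$-th roots of all these numbers. By the Chebotarev density theorem, we can choose a large prime $p$ and an isomorphism $\CC\cong\overline\QQ_p$ under which Frobenius acts on this field as complex conjugation. Then $p$ is good, and all the $w$-th roots in question belong to $\alpha_1(T_1)$. Since $1\in\mathrm{Cl}$, they include the $w$-th roots of unity. From here on, the notation of Section~\ref{sec_family} refers to this prime.

Put $\cT=T(F)\backslash T(\Af)/A^\p$, and let $\Delta$ be the kernel of $\widehat\xi$ on $\cT$. The image of $T_1$ has finite index in $\cT$, and $\widehat\xi=\alpha_1^w$ on $T_1$. So $\Delta$ is finite. By the choice of $p$ we have $\widehat\xi(\cT)=\widehat\xi(T_1)$, that is,
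\begin{equation}\label{eq_Delta}
\cT=\Delta\cdot T_1 .
\end{equation}
We fix representatives in $T(\Af)$ for the elements of $\Delta$. By \eqref{eq_equiv}, the function $\widehat\chi\cdot\f_\chi$ is well defined on $\cT$.

\begin{lemma}\label{lem_vector}
If $(f,\chi)$ is $1$-degenerate, then $\sum_{b\in\Delta}\widehat\chi(b)\,\f_\chi(b)=0$ in $V_1$.
\end{lemma}

\begin{proof}
Call the sum $y$. Let $\zeta\in T_1$ be an element of order $w$. Multiplication by $\zeta$ permutes $\Delta$, so $y=\alpha_1(\zeta)^{j_1}\rho_1(\zeta)^{-1}y$. Hence $\lambda_n(y)=0$ unless $n=j_1+wm$ for some $m\in\ZZ$.

For such an $n$, the function $\widehat\chi\,\widehat\xi^{\,m}\cdot(\lambda_n\circ\f_\chi)$ on $\cT$ is invariant under $T_1$, and on $\Delta$ it agrees with $\widehat\chi\cdot(\lambda_n\circ\f_\chi)$. By \eqref{eq_Delta} and \eqref{eq_period}, $\lambda_n(y)$ is a multiple of $P(f,\chi\xi^m)$, which is zero.
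\end{proof}

\subsection{Independence of CM points}
We write $u^-(x)=\left(\begin{smallmatrix}1&0\\x&1\end{smallmatrix}\right)$, and $G_1^+$ for the image of $\SL_2(\Qp)$ in $G_1$. We need the following consequence of Ratner's theorem.

\begin{theorem}[{Cornut--Vatsal \cite[Proposition~2.35]{CV05}; see also \cite{Sh}}]\label{thm_CV}
Let $\Gamma_1,\dots,\Gamma_n$ be cocompact lattices in $\SL_2(\Qp)$. Suppose that for $i\ne i'$, no conjugate of $\Gamma_i$ by an element of $u^-(\Qp)$ is commensurable with $\Gamma_{i'}$. Then the sets $\{(u^-(x),\dots,u^-(x)):|x|=p^m\}$ become equidistributed in $\prod_i\Gamma_i\backslash\SL_2(\Qp)$ as $m\to\infty$.
\end{theorem}

The subset $\bigcup_{b,b'\in\Delta}b_\p^{-1}G(F)b'_\p$ of $G_1$ is countable. A non-trivial unipotent element fixes only one point of $\mathbb P^1(\Qp)$, and $K$ acts transitively on this uncountable set. After composing the isomorphism $G_1\cong\PGL_2(\Qp)$ with conjugation by an element of $K$, we may therefore assume that this subset contains no $u^-(x)$ with $x\ne0$.

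\begin{lemma}\label{lem_indep}
Let $\theta:\Delta\to\FF^\times$ be a function and let $v\in C(\cY,\FF)$. Suppose that for infinitely many $m\ge1$ we have
\[
\sum_{b\in\Delta}\theta(b)\,v(b\,u^-(x))=0\qquad\text{whenever }|x|=p^m .
\]
Then $v$ is constant on $bG_1^+$ for each $b\in\Delta$.
\end{lemma}

\begin{proof}
The function $v$ is fixed by a compact open subgroup away from $\p$. So $h\mapsto v(bh)$ is a locally constant function on $\Gamma_b\backslash\SL_2(\Qp)$, where $\Gamma_b$ is a cocompact lattice commensurable with $b_\p^{-1}\Gamma_Bb_\p$. Here $\Gamma_B$ is a fixed $\p$-arithmetic group of elements of reduced norm one in $B$. The commensurator of $\Gamma_B$ in $G_1$ is $G(F)$. This follows from the Skolem--Noether theorem, because every subgroup of finite index in $\Gamma_B$ spans $B$ over $F$.

Suppose that $u^-(x)^{-1}\Gamma_bu^-(x)$ is commensurable with $\Gamma_{b'}$. Then $b_\p u^-(x)(b'_\p)^{-1}\in G(F)$. So $x=0$, and $b_\p/b'_\p\in G(F)\cap T_1=T(F)$. The class of $b/b'$ in $\cT$ is thus represented by an element $a\in T(\Af)$ with $a_\p=1$, and $\xi(a)=\widehat\xi(a)=1$.

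Write a positive power of $a$ as $\gamma a'$ with $\gamma\in T(F)$ and $a'\in A$. Applying $\xi$ gives $\alpha_1(\gamma)^w=1$, so $\gamma$ has finite order. As $T(\Af)/A$ is torsion-free, we get $a\in A$, and hence $a\in A^\p$. So $b=b'$ in $\Delta$.

Theorem~\ref{thm_CV} therefore applies to the lattices $\Gamma_b$. It shows that the locally constant function $(h_b)_b\mapsto\sum_b\theta(b)v(bh_b)$ vanishes identically. Varying one $h_b$ at a time proves the lemma.
\end{proof}

Let $\cY^0$ and $\cY^1$ be the subsets of $\cY$ on which $\eta_B$ equals $1$ and $-1$, respectively. Both are stable under $\prod_iK_i$, $G_1^+$ and $A$. The element $t=\diag(p,1)\in G_1$ interchanges them, since $\p$ is inert. We have
\begin{equation}\label{eq_SA}
\text{the image of }T(\Af)\,G_1^+\text{ is dense in }\cY^0 .
\end{equation}
Indeed, by class field theory, a finite id\`ele in the kernel of $\eta$ is the product of a norm from $E$ and a totally positive element of $F^\times$. The latter is a reduced norm from $B^\times$, and \eqref{eq_SA} follows from strong approximation.

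\subsection{A finiteness statement modulo $p$}
For $(f,\chi)\in\Omega$, the character $\widehat\chi$ factors through the profinite group $T(F)\backslash T(\Af)/(A\cap U^p)$, which has an open pro-$p$ subgroup. So there are only finitely many possibilities for its reduction $\theta$. We enlarge $L$ so that they all take values in $\FF^\times$; this preserves Proposition~\ref{prop_family}. Fix one such $\theta$.

For $i\in\{0,1\}$, let $\Pi^i$ be the space of $v\in C(\cY,\FF)$ which are supported on $\cY^i$, are killed by $z_1^2,\dots,z_s^2$, and satisfy $v(ya)=\theta(a)^{-1}v(y)$ for $a\in A^\p$. By Proposition~\ref{prop_family}(i), the sum $\Pi=\Pi^0\oplus\Pi^1$ is an admissible representation of $G_1$ of finite length. Define a linear form on $\Pi$ by
\[
e(v)=\sum_{b\in\Delta}\theta(b)\,v(b).
\]
It vanishes on $\Pi^1$.

\begin{proposition}\label{prop_modp}
The space $R_\theta=\{v\in\Pi^0:e(\kappa v)=0\text{ for all }\kappa\in K\}$ is finite-dimensional.
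\end{proposition}

\begin{proof}
We use the notation of \S\ref{subsec_Colmez}, with $W$ chosen to be the sum of its intersections with $\Pi^0$ and $\Pi^1$. Then $\Pi_+=\Pi_+^0\oplus\Pi_+^1$ and $D=D^0\oplus D^1$, and $\psi$ interchanges $D^0$ and $D^1$. Let $D'\subset D^0$ be the $\FF((X))$-span of the $\Gamma$-orbit of $e|_{\Pi_+}$. We claim that $D'=D^0$.

Suppose that this fails. By Lemma~\ref{lem_descent}, $\psi^{2m}(D')$ is a proper subspace of $D^0$ for every $m\ge1$. It contains the images of the linear forms
\begin{equation}\label{eq_forms}
v\longmapsto e(\beta t^{2m}v),\qquad\beta\in B_0:=\left(\begin{smallmatrix}\Zp^\times&\Zp\\0&1\end{smallmatrix}\right).
\end{equation}
So these forms map to zero in a non-zero free $\FF[[X]]$-quotient of $(\Pi^0_+)^\vee$. Dually, for every $n$ they all vanish on some $n$-dimensional subspace of the finite space $\Pi_+^0[X^n]$. Take $n$ larger than the dimension of $\Pi^{G_1^+}$, which is finite by admissibility. By the pigeonhole principle, there is one vector $v\in\Pi_+^0$, not fixed by $G_1^+$, on which the forms \eqref{eq_forms} vanish for infinitely many $m$.

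In $G_1$ we have the identity
\[
u^-(x)=u(x^{-1})\diag(x^{-2},1)\,w_0\,u(x^{-1}),\qquad w_0=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right).
\]
Put $v'=w_0^{-1}v\in\Pi^0$. If $|x|=p^m$ with $m$ large, then $u(x^{-1})$ fixes $v'$, and so $u^-(x)v'\in B_0t^{2m}v$. For $y\in\Zp^\times$ we have $u^-(x)\diag(y,1)=\diag(y,1)u^-(xy)$, so the same is true of $u^-(x)\diag(y,1)v'$. Lemma~\ref{lem_indep} thus applies to each of the functions $\diag(y,1)v'$.

It follows that $v'$ is constant on every $G_1^+$-orbit in $bKG_1^+$, for all $b\in\Delta$. By \eqref{eq_Delta} and the equivariance under $A^\p$, it is constant on $aG_1^+$ for every $a\in T(\Af)$. By \eqref{eq_SA} and continuity, $v'$ is fixed by $G_1^+$. Then so is $v$. This contradiction proves the claim.

The claim says that the $\FF[[X]]$-module generated by the $B_0$-translates of $e$ has finite codimension in $(\Pi_+^0)^\vee$. Hence $R_\theta\cap\Pi_+$ is finite-dimensional. The quotient $R_\theta/(R_\theta\cap\Pi_+)$ embeds $K^1$-equivariantly in $\Pi/\Pi_+$. By Proposition~\ref{prop_Ch}(ii), the characteristic variety $\Ch(R_\theta)$ is therefore contained in a single line. But $R_\theta$ is stable under $K$, so $\Ch(R_\theta)$ is stable under the coadjoint action of $K$, which preserves no line. So $\Ch(R_\theta)\subset\{0\}$, and $R_\theta$ is finite-dimensional.
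\end{proof}

\subsection{Proofs of the main results}\label{subsec_end}

\begin{proof}[Proof of Theorem~\ref{thm_prog}]
Let $(f,\chi)$ be a $1$-degenerate pair, and let $\theta$ be the reduction of $\widehat\chi$. Put $\f^0=\frac12(\f_\chi+\eta_B\f_\chi)$. This function agrees with $\f_\chi$ on $\cY^0$ and vanishes on $\cY^1$.

We first check that $\f^0\ne0$. Otherwise the span of $\widetilde f(\cY^0)$ is a proper subspace of $V$ that is stable under $\prod_iK_i$. As $V$ is irreducible, $\widetilde f$ then vanishes on $\cY^0$. This means that $\eta_Bf=-f$, which forces $\pi\cong\pi\otimes\eta$, contrary to Definition~\ref{def_period}(i).

Since $V_1$ is an irreducible representation of $K$, it follows that the functions $\lambda\circ\f^0$ with $\lambda\in V_1^*$ form a $K$-stable space of dimension $k_1-1$. This space is defined over a finite extension of $L$, with residue field $\FF''$ say. Let $R\subset C(\cY,\FF'')$ be the reduction of its lattice of integral-valued functions. Then $R$ is $K$-stable and has dimension $k_1-1$.

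The form $\eta_Bf$ is again an eigenform, and the function attached to $(\eta_Bf,\chi)$ is $\eta_B\f_\chi$. By Proposition~\ref{prop_family}(ii), for each $l$ there are $c$ and $c'$ of absolute value less than one such that $(z_l-c)(z_l-c')\f^0=0$. So $z_l^2$ kills $R$. Together with \eqref{eq_equiv}, this shows that $R\subset\Pi^0\otimes\FF''$. By Lemma~\ref{lem_vector}, the form $e$ vanishes on $R$. Hence $R\subset R_\theta\otimes\FF''$, and
\[
k_1-1\le\max_\theta\dim R_\theta .
\]
The right-hand side is finite by Proposition~\ref{prop_modp}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
Suppose that the theorem fails for some $\delta$. Then there are counterexamples $(\pi_n,\chi_n,H_n)$ with $H_n\to\infty$. After passing to a subsequence, they all give rise to the same $B$ and $\chi_0$. Lemma~\ref{lem_test} provides eigenforms $f_n\in\pi_n^B$. By \eqref{eq_wald}, the triples $(f_n,\chi_n,H_n)$ satisfy the hypotheses of Proposition~\ref{prop_AP}. Its conclusion contradicts Theorem~\ref{thm_prog}.
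\end{proof}

\appendix

\section{Mod $p$ representations and $(\vp,\Gamma)$-modules}\label{app}
This appendix is purely local. Let $p\ge5$ and let $\FF$ be a finite field of characteristic $p$. Put $K=\PGL_2(\Zp)$ and let $K^1$ be its first congruence subgroup. Write $t=\diag(p,1)$ and $u(a)=\left(\begin{smallmatrix}1&a\\0&1\end{smallmatrix}\right)$. Throughout, $\Pi$ is an admissible smooth representation of $\PGL_2(\Qp)$ over $\FF$, of finite length.

\subsection{Colmez's functor and Frobenius descent}\label{subsec_Colmez}
Choose a finite-dimensional $K$-stable subspace $W$ that generates $\Pi$, and put
\[
\Pi_+=\sum_{n\ge0,\ a\in\Zp}u(a)t^nW .
\]
The dual $\Pi_+^\vee$ is a module over $\FF[[X]]$, where $X=u(1)-1$. The group $\Gamma=\Zp^\times$ acts on it semilinearly through the matrices $\diag(\gamma,1)$.

By Colmez \cite[Chapter~IV, Th\'eor\`eme~IV.2.13]{Col}, the module $\Pi_+^\vee$ is finitely generated over $\FF[[X]]$, and $D=\Pi_+^\vee[1/X]$ is an \'etale $(\vp,\Gamma)$-module over $\FF((X))$ whose operator $\psi$ is the transpose of $t:\Pi_+\to\Pi_+$. Enlarging $W$ changes $\Pi_+$ only by a finite-dimensional space, so any $W$ may be used. Recall that $D=\bigoplus_{a=0}^{p-1}(1+X)^a\vp(D)$, and that $\vp\circ\psi$ is the projection to the summand with $a=0$.

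For $m\ge1$, let $\gamma_m\in\Gamma$ denote the element $(1+p)^{p^{m-1}}$.

\begin{lemma}\label{lem_gamma}
There exist an integer $c\ge1$ and an $\FF[[X]]$-lattice $D^+\subset D$ such that
\[
(\gamma_m-1)X^aD^+\subset X^{a+p^m-p^{m-c}}D^+\qquad\text{for all }m\ge c\text{ and }a\in\ZZ.
\]
\end{lemma}

\begin{proof}
The image $D_0$ of $\Pi_+^\vee$ in $D$ is a $\Gamma$-stable lattice. Choose $c$ such that $\gamma_c$ acts trivially on $D_0/XD_0$, and let $D^+$ be the lattice spanned by $\vp^c(D_0)$. Then $(\gamma_c-1)\vp^c(D_0)\subset X^{p^c}D^+$, and $\gamma_c(X)\equiv X\bmod X^{p^c}$. This proves the case $m=c$. The general case follows from $\gamma_m-1=(\gamma_c-1)^{p^{m-c}}$.
\end{proof}

\begin{lemma}\label{lem_descent}
Let $D'\subset D$ be a $\Gamma$-stable $\FF((X))$-subspace. Then $\psi(D')$ is a $\Gamma$-stable $\FF((X))$-subspace of the same dimension.
\end{lemma}

\begin{proof}
Let $(e_i)$ be a basis of $D$, and write $v\in D$ as $\sum_ia_i(X)\vp(e_i)$. By Lemma~\ref{lem_gamma}, the $X$-adic valuation of $(\gamma_m-1)\vp(e_i)=\vp((\gamma_m-1)e_i)$ is at least $(p-1)p^m-O(1)$. We also have $\gamma_m(1+X)\equiv(1+X)(1+X^{p^m})\bmod X^{2p^m}$. Therefore
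\[
\lim_{m\to\infty}X^{-p^m}(\gamma_m-1)v=\sum_i(1+X)\frac{da_i}{dX}\,\vp(e_i)=:\nabla v .
\]
The subspace $D'$ is closed, so it is stable under $\nabla$.

The operator $\nabla$ acts on $(1+X)^a\vp(D)$ as multiplication by $a$. Hence $D'$ is the direct sum of its intersections with these $p$ summands. In other words, $D'=\bigoplus_a(1+X)^a\vp(D'')$, where $D''=\vp^{-1}(D')$. So $\psi(D')=D''$, and this is a $\Gamma$-stable subspace of the same dimension as $D'$.
\end{proof}

\subsection{Characteristic varieties}
The graded ring of $\FF[[K^1]]$, for the powers of its maximal ideal, is the symmetric algebra of $\mathfrak g=\mathfrak{sl}_2(\FF)$. The symbol of $\exp(pY)-1$ is $Y\bmod p$, and this identification is $K$-equivariant.

For an admissible representation $R$ of $K^1$, let $\Ch(R)\subset\mathfrak g^*$ be the support of the graded module attached to a good filtration of $R^\vee$. We use three standard properties.
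\begin{itemize}
\item In a short exact sequence, $\Ch$ of the middle term is the union of $\Ch$ of the outer terms.
\item If $R^\vee$ is cyclic, then $\Ch(R)$ is cut out by the symbols of the elements that kill a generator.
\item We have $\Ch(R)\subset\{0\}$ if and only if $R$ is finite-dimensional.
\end{itemize}

For $x\in\mathbb P^1(\FF_p)$, let $\ell_x\subset\mathfrak g^*$ be the line that annihilates the Borel subalgebra fixing $x$. Put $\mathcal N=\bigcup_x\ell_x$. A generator of a non-split Cartan subalgebra of $\mathfrak{sl}_2(\FF_p)$ lies in none of these Borel subalgebras, so it does not vanish identically on any $\ell_x$.

\begin{proposition}\label{prop_Ch}\leavevmode
\begin{itemize}
\item[i)] We have $\Ch(\Pi)\subset\mathcal N$.
\item[ii)] The subspace $\Pi_+$ is stable under $K^1$, and $\Ch(\Pi/\Pi_+)\subset\ell_\infty$.
\end{itemize}
\end{proposition}

\begin{proof}
Attach the subspace $hW$ to the vertex $hK$ of the Bruhat--Tits tree. Removing the vertex $K$ leaves $p+1$ branches, indexed by $x\in\mathbb P^1(\FF_p)$. Let $\Pi_x$ be the sum of the subspaces attached to the vertices of the branch $x$. The group $K$ permutes the $\Pi_x$ transitively, and $K^1$ preserves each of them. We have
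\[
\Pi_0=t\Pi_+,\qquad\Pi_+=W+\sum_{x\ne\infty}\Pi_x,\qquad\Pi=\Pi_++\Pi_\infty .
\]
Both assertions thus follow once we show that $\Ch(\Pi_0)\subset\ell_0$.

Identify $\Pi_0^\vee$ with $\Pi_+^\vee$ by means of $t$. Then $X$ acts as $u(p)-1$ and $Y:=\gamma_1-1$ acts as $\diag(1+p,1)-1$. Both are elements of degree one of $\FF[[K^1]]$. Let $c$ be as in Lemma~\ref{lem_gamma} and put $q=p^{c-1}$. The operator $Y^q=\gamma_c-1$ raises the $X$-adic valuation on $D$ by at least $p^c-1\ge q+1$.

Let $v\in\Pi_+^\vee$. The elements $X^{-m(q+1)}Y^{mq}v$ with $m\ge0$ lie in a fixed lattice of $D$. As $\FF[[X]]$ is Noetherian, there are $n\ge1$ and $a_m\in\FF[[X]]$ such that
\[
\mu=Y^{nq}-\sum_{m<n}a_m(X)\,X^{(n-m)(q+1)}\,Y^{mq}
\]
kills the image of $v$ in $D$. Each term of the sum has degree greater than $nq$, so $\mu$ has the same symbol as $Y^{nq}$. The element $\mu v$ lies in the torsion submodule of $\Pi^\vee_+$, which is finite, so a power of $Y$ kills it. Thus every $v$ is killed by an element whose symbol is a power of the symbol of $Y$.

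It follows that the diagonal Cartan subalgebra vanishes on $\Ch(\Pi_0)$. The matrix $\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$ preserves $\Pi_0$, so the conjugate of this subalgebra by that matrix vanishes on $\Ch(\Pi_0)$ too. The two subalgebras span the lower triangular Borel subalgebra, whose annihilator is $\ell_0$.
\end{proof}

\begin{corollary}\label{cor_torus}
Let $T\subset K$ be an unramified non-split maximal torus, and let $\gamma$ be a topological generator of $T\cap K^1$. Then the space of $\gamma$-invariants of $\Pi$ is finite-dimensional.
\end{corollary}

\begin{proof}
By Proposition~\ref{prop_Ch}(i), the symbol of $\gamma-1$ has no zero on $\Ch(\Pi)$ other than the origin. So $\Pi^\vee/(\gamma-1)\Pi^\vee$ is finite.
\end{proof}

\end{document}
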